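\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist,hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}
\crefname{question}{Question}{Questions}
\crefname{claim}{Claim}{Claims}
\newenvironment{proofofclaim}{\noindent\textsc{Proof of Claim:}}{\unskip\nobreak\hfill$\Diamond$\medskip}
\newcommand{\WR}{\mathrm{WReach}}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\title{Induced Minors, Fat Minors, and Weak Coloring Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the vertices of any graph excluding a fixed induced minor, or more generally a fixed fat minor, can be ordered so that, for every $r$, each weak $r$-reachability set is covered by boundedly many balls whose radius does not depend on $r$. These graphs also have centered colorings in the same coarse sense. Two main tools of bounded expansion thus carry over from minor-free classes, at the price of a constant additive error.
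\end{abstract}

\section{Introduction}

How much of the theory of minor-free graphs holds for graphs that only exclude an induced minor?\footnote{Definitions are given in \cref{sec:prelim}.} Two ways of transferring that theory wholesale have been proposed. Lokshtanov and McCarty asked whether such graphs are region intersection graphs over minor-free hosts; Bonnet and Hickingbotham~\cite{BH} showed that they need not be. Georgakopoulos and Papasoglu~\cite{GP} conjectured that graphs excluding a fat minor, which include those excluding an induced minor, are quasi-isometric to minor-free graphs. This is false for fat minors~\cite{DHIM,AD} and open for induced minors.

The tools of the theory therefore have to be rebuilt one at a time. Graphs excluding an induced or fat minor are now known to have
\begin{compactitem}
\item balanced separators of size $O(\sqrt m)$ in the induced case~\cite{DRSW}, and balanced separators covered by $n^{1/2+\varepsilon}$ balls in the fat case~\cite{BLPP},
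\item a metric form of flatness, the property that characterizes nowhere dense classes~\cite{FLMPP}, and
\item bounded Assouad--Nagata dimension~\cite{CH}.
\end{compactitem}
\medskip

Bounded expansion is missing from this list. It is usually exploited through vertex orders. Given a linear order of $V(G)$, let $\WR_r[v]$ be the set of vertices $u$ for which some $v$--$u$ path of length at most $r$ has $u$ as its smallest vertex. Kierstead and Yang~\cite{KY} introduced these sets. Minor-free graphs have orders in which their sizes are bounded by a function of $r$, and this property characterizes bounded expansion~\cite{Zhu}. It holds in induced-minor-free classes that also exclude a biclique subgraph~\cite{Dvorak}, but it fails for cliques. In general, one can only hope to count small balls instead of vertices.

\begin{question}\label{q:main}
Does every graph excluding a fixed induced or fat minor have an order in which each set $\WR_r[v]$ is covered by boundedly many balls of radius independent of~$r$?
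\end{question}

The condition on the radius is the whole point, since one ball of radius $r$ always suffices. We answer \cref{q:main} positively, with a single order for all $r$.

\begin{theorem}\label{thm:main}
For every graph $H$, there are an integer $c$ and a function $f$ with the following property. For every positive integer $K$, every graph with no $K$-fat $H$ minor has a vertex order in which, for all $v$ and $r$, the set $\WR_{rK}[v]$ is covered by at most $f(r)$ balls of radius $cK$.

Moreover, every $H$-induced-minor-free graph has a vertex order in which, for all $v$ and $r$, the set $\WR_r[v]$ is covered by at most $f(r)$ balls of radius $536$.
\end{theorem}

In sparse graphs, coloring greedily along such an order gives the centered, or low tree-depth, colorings of Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{NO,Zhu}. Greedy coloring fails here, because a single ball may already contain every color. The following analogue holds nonetheless.

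\begin{theorem}\label{thm:centered}
For every graph $H$, there are an integer $c$ and a function $f$ with the following property. For all positive integers $K$ and $r$, every graph with no $K$-fat $H$ minor has a vertex coloring with $f(r)$ colors such that, in every connected subgraph of diameter at most $rK$, the vertices of some color form a non-empty set of weak diameter at most $cK$.
\end{theorem}

With \cref{thm:main}, standard arguments for sparse graphs apply with an additive error that does not grow with the distances involved. We give three examples. The last two follow the ideas of~\cite{RSS} and~\cite{EHK}, respectively.

\begin{corollary}\label{cor:main}
For all $H$ and $K$, there is an integer $C$ such that every $n$-vertex graph $G$ with no $K$-fat $H$ minor satisfies the following, for all $\varepsilon>0$ and $r\geq1$.
\begin{compactenum}[(i)]
\item $G$ has a spanning subgraph $G'$ with $O_{H,K,\varepsilon}(n)$ edges such that $d_{G'}\leq(1+\varepsilon)d_G+C$.
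\item For every non-empty $A\subseteq V(G)$, the set $V(G)$ splits into $O_{H,K,r}(|A|)$ classes such that $d(v,a)\leq d(u,a)+C$ whenever $u,v$ are in the same class, $a\in A$, and $d(u,a)\leq r$.
\item The vertices have labels of $O_{H,K,r}(\log n)$ bits such that the labels of $u$ and $v$ determine an upper bound on $d(u,v)$, which is at most $d(u,v)+C$ whenever $d(u,v)\leq r$.
\end{compactenum}
\end{corollary}

The closest earlier result is the flatness theorem of Filtser, Le, M\"ahlmann, Pilipczuk, and Pilipczuk~\cite{FLMPP}, which builds on work of Bourneuf and Pilipczuk~\cite{BP} on minor-free metrics. It needs only shallow fat minors to be excluded, and it is a coarse form of nowhere denseness. Our theorems assume exclusion at every depth, and give a coarse form of bounded expansion. We do not obtain a quasi-isometry: we leave open whether induced-minor-free graphs are quasi-isometric to minor-free graphs, or even to graphs of bounded expansion.

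Both theorems come from one induction principle for families of short paths (\cref{lem:principle}). It alternates two steps, as in the splitter game of Grohe, Kreutzer, and Siebertz~\cite{GKS}. The first step passes to a subfamily of bounded diameter, by applying the dimension theorem of~\cite{CH} to the graph in which every path of the family is made a clique. The second step discards the paths that come close to a few vertices. If neither step can shrink a parameter too much, then that parameter is bounded, because many rounds would produce a fat clique minor. Taking the parameter to be a density gives \cref{thm:main}. Taking it to be a chromatic number gives \cref{thm:centered}. The function $f$ comes from Ramsey's theorem and grows very fast.

\section{Preliminaries}\label{sec:prelim}

We write $[i]$ for $\{1,\ldots,i\}$. All graphs are finite.

\subsection{Standard graph-theoretic notation}

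The \emph{length} of a path is its number of edges, possibly zero. A set of vertices is \emph{connected} if it induces a connected graph. We write $d_G$, or simply $d$, for the distance in $G$ between vertices, sets, or paths. The \emph{ball} $B(v,\rho)$ consists of the vertices at distance at most $\rho$ from $v$. The \emph{weak diameter} of a set is the largest distance in $G$ between two of its vertices. A set is \emph{$\rho$-scattered} if its vertices are pairwise at distance more than $\rho$. Note that the balls of radius $\rho$ around a maximal $\rho$-scattered subset of $S$ cover $S$. The power $G^K$ has vertex set $V(G)$, and joins distinct vertices at distance at most $K$.

\subsection{Induced minors and fat minors}

A graph $H$ is an \emph{induced minor} of $G$ if there are disjoint connected sets $(X_v:v\in V(H))$ in $G$ such that, for $u\neq v$, an edge joins $X_u$ and $X_v$ exactly when $uv\in E(H)$.

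A \emph{$K$-fat model} of $H$ in $G$ is a family $(X_a:a\in V(H)\cup E(H))$ of connected sets such that
\begin{compactitem}
\item $X_v\cap X_e\neq\emptyset$ whenever $v$ is an end of $e$, and
\item $d(X_a,X_b)\geq K$ for every other pair of distinct $a,b\in V(H)\cup E(H)$.
\end{compactitem}
\medskip
If there is one, then $H$ is a \emph{$K$-fat minor} of $G$. A $K$-fat model of $K_h$ contains one of every graph with at most $h$ vertices.

The next lemma collects three elementary facts. The first is folklore and the second is from~\cite{DHIM}.

\begin{lemma}\label{lem:basic}
Let $G$ and $H$ be graphs.
\begin{compactenum}[(i)]
\item If $G$ is $H$-induced-minor-free, then $G$ has no $3$-fat $H$ minor.
\item If $G$ has no $K$-fat $H$ minor, then $G^K$ has no $3$-fat $H$ minor.
\item Let $\PP$ be a family of paths of $G$, and let $G^+$ be obtained from $G$ by making $V(P)$ a clique for each $P\in\PP$. If $G$ has no $3$-fat $H$ minor, then $G^+$ has no $5$-fat $H$ minor.
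\end{compactenum}
\end{lemma}

\begin{proof}
(i) Take a $3$-fat model. For each edge $e=uv$, add to $X_u$ the interior of a shortest $X_u$--$X_v$ path of $G[X_e]$. The enlarged sets show that $H$ is an induced minor.

(ii) Take a $3$-fat model in $G^K$, and add to each set all vertices within distance $\lfloor K/2\rfloor$ of it in $G$. The new sets are connected in $G$. Two sets at distance at least 3 in $G^K$ were more than $2K$ apart in $G$, and remain more than $K$ apart.

(iii) Take a $5$-fat model in $G^+$, and add to each set all the paths of $\PP$ that it meets. The new sets are connected in $G$. Each set gained only $G^+$-neighbors. Hence the pairs that must be far apart are at distance at least 3 in $G^+$, and so also in $G$.
\end{proof}

\subsection{The dimension theorem}

A \emph{$(k,\delta,D)$-partition} of $G$ is a partition of $V(G)$ into parts of weak diameter at most $D$, with a $k$-coloring of the parts in which distinct parts of the same color are at distance more than $\delta$.

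It is proved in \cite[Theorem~1]{CH} that, for every $H$, the graphs with no $K$-fat $H$ minor form a class whose Assouad--Nagata dimension is bounded in terms of $H$. We only use the following weaker statement, which is immediate from the definition of that dimension.

\begin{theorem}[\cite{CH}]\label{thm:dim}
For all $H$, $K$, and $\delta$, there are positive integers $k$ and $D$ such that every graph with no $K$-fat $H$ minor has a $(k,\delta,D)$-partition.
\end{theorem}

\section{Proof of \cref{thm:main,thm:centered}}

We first treat graphs that exclude a $3$-fat clique. The general statements are derived at the end of the section.

Fix $h\geq2$ and a graph $G$ with no $3$-fat $K_h$ minor. By \cref{thm:dim}, there are $k$ and $D_0$, depending only on $h$, such that every graph with no $5$-fat $K_h$ minor has a $(k,2,D_0)$-partition. Let $D:=D_0+2$. Let $\Delta:=0$ if no induced subgraph of $G$ has a $3$-fat $K_h$ minor, and $\Delta:=D$ otherwise. We set
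\[
\mu:=\Delta+24,\qquad \lambda:=2\mu,\qquad \sigma:=2(2\lambda+2+\mu),\qquad L:=2(\sigma+\mu).
\]
Thus $L=22\mu+8$, which is $536$ when $\Delta=0$. The numbers produced below may depend on $h$ and $\Delta$, but not otherwise on $G$.

\medskip
\textbf{Spiders.}
An \emph{$(\alpha,R)$-spider at} a vertex $s$ is a family of paths, called \emph{legs}, such that each leg has length at most $R$, each leg starts in $B(s,2\alpha+2)$, and distinct legs are at distance more than $\alpha$. The last vertex of a leg is its \emph{foot}.

\begin{lemma}\label{lem:spider}
For all positive integers $\alpha,R,m$, there is an integer $N$ such that the following holds. Let $P_1,\ldots,P_N$ be paths of length at most $R$ whose first vertices are pairwise at distance at most $\alpha$, and whose last vertices are pairwise at distance more than $\alpha$. Then $m$ of them have terminal subpaths that form an $(\alpha,R)$-spider at the first vertex of any one of these subpaths.
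\end{lemma}

\begin{proof}
For $0\leq a\leq R$, let $x_i^a$ be the vertex $a$ steps before the end of $P_i$, or its first vertex if $P_i$ is shorter than that. Color each pair $i<j$ with a pair $(a,b)$ that satisfies $d(x_i^a,x_j^b)\leq\alpha$ and minimizes $\max(a,b)$. The pair $(R,R)$ satisfies the inequality, and $(0,0)$ does not.

For $N$ large, Ramsey's theorem gives $m+2$ indices all of whose pairs have the same color $(a,b)$. Let $p$ and $q$ be the smallest and the largest of them, let $J$ be the set of the others, and let $t:=\max(a,b)\geq1$. For $j\in J$, let $Q_j$ be the subpath of $P_j$ from $x_j^{t-1}$ to $x_j^0$. By the minimality of $t$, these paths are pairwise at distance more than $\alpha$.

If $a=t$, then $x_j^t\in B(x_q^b,\alpha)$ for every $j\in J$. If $b=t$, then $x_j^t\in B(x_p^a,\alpha)$ for every $j\in J$. In both cases, the vertices $x_j^{t-1}$ are pairwise at distance at most $2\alpha+2$.
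\end{proof}

The next lemma will bound the number of rounds in our induction. It is a flatness statement in the spirit of~\cite{FLMPP}. We need the distance 24 not to depend on $\ell$, so we give a direct proof.

\begin{lemma}\label{lem:sequence}
For every positive integer $\ell$, there is an integer $n$ such that $G$ does not contain vertices $z_1,\ldots,z_n$ and $z_i$--$z_j$ paths $P_{ij}$ of length at most $\ell$, for $1\leq i<j\leq n$, with
\begin{equation}\label{eq:far}
d(P_{ij},P_{i'j'})>24\qquad\text{whenever } i<j<i'<j'.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that they exist for a sufficiently large $n$. Let $q:=3h^4(\ell+1)+1$.

\begin{claim}\label{clm:hubs}
There are vertices $c_1,\ldots,c_q$ pairwise at distance more than $24$, a set $J\subseteq[n]$ of size $q$, and for each $a\in[q]$ a $(4,\ell)$-spider $(Q_{a,j}:j\in J)$ at $c_a$ in which $Q_{a,j}$ has foot $z_j$.
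\end{claim}

\begin{proofofclaim}
Let $J_0:=\{2,\ldots,n-1\}$. For $j<j'$ in $J_0$, applying \eqref{eq:far} to $P_{1j}$ and $P_{j'n}$ gives $d(z_j,z_{j'})>24$.

For $a=1,\ldots,q$, let $i_a:=\min J_{a-1}$. Apply \cref{lem:spider} with $\alpha=4$ to the paths $P_{i_aj}$ with $j\in J_{a-1}\setminus\{i_a\}$, which all start at $z_{i_a}$. This gives legs $Q_{a,j}\subseteq P_{i_aj}$ for all $j$ in some set $J'_a$. Let $i'_a:=\min J'_a$, let $c_a$ be the first vertex of $Q_{a,i'_a}$, and let $J_a:=J'_a\setminus\{i'_a\}$.

If $n$ is large enough in terms of $h$ and $\ell$, we can do this so that $J:=J_q$ has size $q$. We have $c_a\in V(P_{i_ai'_a})$ and $i_1<i'_1<i_2<i'_2<\cdots$. By \eqref{eq:far}, the vertices $c_a$ are pairwise at distance more than 24.
\end{proofofclaim}

Choose $a_u\in[q]$ for each vertex $u$ of $K_h$, and $j_e\in J$ for each edge $e$ of $K_h$, all independently and uniformly at random. Set
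\[
X_u:=B(c_{a_u},10),\qquad X_e:=V(Q_{a_u,j_e})\cup V(Q_{a_v,j_e})\quad\text{for } e=uv.
\]
The set $X_e$ is connected through $z_{j_e}$, and it meets $X_u$ and $X_v$. These sets form a $3$-fat model of $K_h$ unless one of the following events occurs.
\begin{compactitem}
\item $a_u=a_v$ for some $u\neq v$. For given $u,v$, this has probability $1/q$. If $a_u\neq a_v$, then $d(X_u,X_v)>4$.
\item $d(Q_{a_u,j_e},X_w)\leq2$ for some $u\in e$ and $w\notin e$. Each vertex is within distance 12 of at most one $c_a$. So, given $a_u$ and $j_e$, at most $\ell+1$ values of $a_w$ cause this.
\item $d(Q_{a_u,j_e},Q_{a_w,j_{e'}})\leq2$ for some $e\neq e'$, $u\in e$, and $w\in e'$. Each vertex is within distance 2 of at most one leg of the spider at $c_{a_w}$. So, given $a_u$, $a_w$, and $j_e$, at most $\ell+1$ values of $j_{e'}$ cause this.
\end{compactitem}
\medskip
There are at most $3h^4$ events, each of probability at most $(\ell+1)/q$. Some choice avoids them all and gives a $3$-fat $K_h$ minor, a contradiction.
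\end{proof}

\textbf{The induction principle.}
Families of paths are indexed, so a path may be repeated. A \emph{grouping} of a family $\PP$ is a partition of $\PP$ into non-empty \emph{groups}, with a $k$-coloring of the groups such that paths in distinct groups of the same color are vertex-disjoint. We write $V(\PP)$ for the set of vertices on paths of $\PP$. For $Y\subseteq V(G)$, let $\PP-Y$ be the family of those paths of $\PP$ that are at distance more than $\mu$ from every vertex of $Y$.

\begin{lemma}\label{lem:group}
Let $R\geq1$. Every family $\PP$ of paths of length at most $R$ has a grouping with the following property. For each group $\QQ$, any two vertices of $V(\QQ)$ are joined in $G$ by a path of length at most $DR$, all of whose vertices are within distance $\Delta$ of $V(\PP)$.
\end{lemma}

What matters is that $\Delta$ does not depend on $R$.

\begin{proof}
Let $G_0:=G[V(\PP)]$ if $\Delta=0$, and $G_0:=G$ otherwise. In both cases, $G_0$ has no $3$-fat $K_h$ minor. Obtain $G^+$ from $G_0$ by making each path of $\PP$ a clique. By \cref{lem:basic}(iii), $G^+$ has a $(k,2,D_0)$-partition. Group the paths according to the part containing their first vertex, and give each group the color of that part. If two paths intersect, then their first vertices are at distance at most 2 in $G^+$. So this is a grouping.

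Two vertices of $V(\QQ)$ are joined in $G^+$ by a path of length at most $D_0+2=D$. Replace each of its edges that is not in $G_0$ by a subpath of a member of $\PP$. The result is a walk in $G_0$ of length at most $DR$. It starts in $V(\PP)$, and at most $D$ of its edges lie on no path of $\PP$. Hence it stays within distance $D$ of $V(\PP)$. If $\Delta=0$, it stays in $V(\PP)=V(G_0)$. This walk contains the required path.
\end{proof}

\begin{lemma}\label{lem:principle}
For every $R\geq1$, there are integers $n$ and $b$ such that the following holds. Let $\PP_0$ be a family of paths of length at most $R$, and let $g\colon[1,\infty)\to[1,\infty)$ be non-decreasing with $g(x)\geq x$. Let $\varphi$ map the subfamilies of $\PP_0$ to $[1,\infty)$, with $\varphi(\emptyset)=1$. Suppose that for every non-empty $\PP\subseteq\PP_0$,
\begin{compactenum}[(a)]
\item every grouping of $\PP$ has a group $\QQ$ with $\varphi(\PP)\leq g(\varphi(\QQ))$, and
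\item $\varphi(\PP)\leq g(\varphi(\PP-Y))$ for every set $Y$ of at most $b$ vertices.
\end{compactenum}
Then $\varphi(\PP_0)\leq g^{\circ 2n}(1)$, where $g^{\circ 2n}$ is the $2n$-th iterate of $g$.
\end{lemma}

\begin{proof}
Let $n$ be given by \cref{lem:sequence} for $\ell:=DR$, and let $b:=n(\ell+1)$. We build families
\[
\PP_0\supseteq\QQ_1\supseteq\PP_1\supseteq\QQ_2\supseteq\PP_2\supseteq\cdots
\]
in at most $n$ rounds. Round $j$ is played if $\PP_{j-1}$ is non-empty.

In round $j$, apply \cref{lem:group} to $\PP_{j-1}$, let $\QQ_j$ be a group given by (a), and pick $z_j\in V(\QQ_j)$. For each $i<j$, both $z_i$ and $z_j$ lie in $V(\QQ_i)$. They are therefore joined by a path $P_{ij}$ of length at most $\ell$ that stays within distance $\Delta$ of $V(\PP_{i-1})$. Let $Y_j:=\bigcup_{i<j}V(P_{ij})$ and $\PP_j:=\QQ_j-Y_j$. Since $|Y_j|\leq b$, conditions (a) and (b) give
\[
\varphi(\PP_{j-1})\leq g(g(\varphi(\PP_j))).
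\]

Suppose that all $n$ rounds are played, and let $i<j<i'<j'$. Every vertex of $P_{i'j'}$ is within distance $\Delta$ of $V(\PP_{i'-1})\subseteq V(\PP_j)$. The set $V(\PP_j)$ is at distance more than $\mu=\Delta+24$ from $P_{ij}$. So \eqref{eq:far} holds, contradicting the choice of $n$. Hence $\PP_j=\emptyset$ for some $j<n$, and $\varphi(\PP_0)\leq g^{\circ2j}(1)\leq g^{\circ2n}(1)$.
\end{proof}

\textbf{Construction of the order.}
We first apply \cref{lem:principle} to a density. This shows that few vertices carry large spiders. Call a $(\lambda,R)$-spider an \emph{$R$-spider into $S$} if its feet lie in $S$ and are pairwise at distance more than $L$.

\begin{lemma}\label{lem:density}
For every $R\geq1$, there is a positive integer $M(R)$ such that the following holds. Let $X$ be a maximal $\sigma$-scattered subset of a set $S\subseteq V(G)$, and let $m\geq1$. Then at most $M(R)|X|/m$ vertices $s\in X$ have an $R$-spider into $S$ at $s$ with $m$ legs.
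\end{lemma}

\begin{proof}
Let $I\subseteq X$ be the set of these vertices, and assume that it is non-empty. Fix a spider for each $s\in I$. For each of its legs, form a walk with three portions:
\begin{compactitem}
\item a shortest path from $s$ to the first vertex of the leg,
\item the leg itself, and
\item a shortest path from its foot to $X$, which has length at most $\sigma$.
\end{compactitem}
\medskip
As $L\geq2\sigma$, the $m$ walks from $s$ end at distinct vertices of $X$. The pairs of ends of our walks are thus the edges of a simple bipartite graph $F$ between $I$ and a copy of $X$, with $m|I|$ edges.

In each walk, choose a path with the same ends. Let $\PP_0$ be the family of these paths, indexed by $E(F)$. They have length at most $R':=2\lambda+2+R+\sigma$. Let $n$ and $b$ be given by \cref{lem:principle} for $R'$. For non-empty $\PP\subseteq\PP_0$, let $\nu(\PP)$ be the number of vertices of $F$ incident to the corresponding edges, and let
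\[
\varphi(\PP):=1+|\PP|/\nu(\PP).
\]
We set $\varphi(\emptyset):=1$.

\begin{claim}\label{clm:tame}
Conditions (a) and (b) of \cref{lem:principle} hold with $g(x):=kx+3b$.
\end{claim}

\begin{proofofclaim}
In a grouping of $\PP$, each vertex of $F$ is incident to edges of at most one group of each color. So $\sum_\QQ\nu(\QQ)\leq k\nu(\PP)$, while $\sum_\QQ|\QQ|=|\PP|$. Some group $\QQ$ therefore satisfies $\varphi(\PP)\leq k\varphi(\QQ)$. This proves (a).

For (b), we show that at most $3\nu(\PP)$ paths of $\PP$ come within distance $\mu$ of any given vertex $y$. Since $I$ is $\sigma$-scattered, at most one $s\in I$ satisfies $d(s,y)\leq2\lambda+2+\mu=\sigma/2$. As $F$ is simple, this $s$ accounts for at most $\nu(\PP)$ paths.

Now consider any other $s\in I$. The first portions of its walks avoid $B(y,\mu)$. At most one of its legs meets this ball, because legs are more than $\lambda=2\mu$ apart. At most one of the third portions meets it, because feet are more than $L=2(\sigma+\mu)$ apart. So $s$ accounts for at most two paths, and at most $\nu(\PP)$ such vertices $s$ contribute.

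It follows that $|\PP|\leq|\PP-Y|+3b\,\nu(\PP)$ whenever $|Y|\leq b$. Deleting paths cannot increase $\nu$, so $\varphi(\PP)\leq\varphi(\PP-Y)+3b$.
\end{proofofclaim}

By \cref{lem:principle}, $m|I|=|\PP_0|\leq g^{\circ2n}(1)\,\nu(\PP_0)\leq2g^{\circ2n}(1)\,|X|$. We can take $M(R):=2g^{\circ2n}(1)$.
\end{proof}

We now build the order from its largest vertex downwards, as one does for admissibility in sparse graphs.

\begin{lemma}\label{lem:order}
There is a function $N$ such that $G$ has a vertex order with the following property. For every $r\geq1$, there is no family of $N(r)$ paths of length at most $r$ such that
\begin{compactitem}
\item the first vertices are pairwise at distance at most $\lambda$,
\item the last vertices are pairwise at distance more than $L$, and
\item the last vertex of each path is its smallest vertex.
\end{compactitem}
\end{lemma}

\begin{proof}
Let $m(R):=2^{R+1}M(R)$. Say that $s$ is \emph{crowded for} $S$ if, for some $R\geq1$, there is an $R$-spider into $S$ at $s$ with $m(R)$ legs.

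Let $S$ be non-empty, and let $X$ be a maximal $\sigma$-scattered subset of $S$. By \cref{lem:density}, at most $\sum_{R\geq1}2^{-R-1}|X|=|X|/2$ vertices of $X$ are crowded for $S$. So some vertex of $S$ is not crowded for $S$. Starting from $S=V(G)$, repeatedly declare such a vertex to be the largest of $S$, and remove it from $S$. In the resulting order, no vertex $s$ is crowded for $\{u:u\leq s\}$.

Let $N(r)$ be given by \cref{lem:spider} for $\lambda$, $r$, and $m(r)$, and suppose that a family as in the statement exists. We obtain a $(\lambda,r)$-spider with $m(r)$ legs, which are terminal subpaths of members of the family. Let $s$ be the first vertex of the leg with the largest foot. That foot is the smallest vertex of its leg, so all the feet lie in $\{u:u\leq s\}$. They are pairwise at distance more than $L$. Hence $s$ is crowded for $\{u:u\leq s\}$, a contradiction.
\end{proof}

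Fix this order. The next two lemmas are our theorems for $3$-fat minors.

\begin{lemma}\label{lem:wreach}
For all $v$ and $r$, the set $\WR_r[v]$ is covered by at most $N(r)$ balls of radius $L$.
\end{lemma}

\begin{proof}
Take a maximal $L$-scattered subset of $\WR_r[v]$, and a witnessing path from $v$ to each of its vertices. By \cref{lem:order}, there are fewer than $N(r)$ of them.
\end{proof}

\begin{lemma}\label{lem:color}
For every $r\geq1$, there is an integer $N'(r)$ such that $G$ has a coloring with $N'(r)$ colors in which $u$ and $v$ get different colors whenever $u\in\WR_r[v]$ and $d(u,v)>2L$.
\end{lemma}

\begin{proof}
For each such pair, fix a path of length at most $r$ from $v$ to $u$ whose smallest vertex is $u$. Let $\PP_0$ be the family of these paths. For $\PP\subseteq\PP_0$, let $F(\PP)$ be the graph on $V(G)$ that joins the two ends of each path of $\PP$, and let $\varphi(\PP)$ be its chromatic number. We have to bound $\varphi(\PP_0)$.

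Let $n$ and $b$ be given by \cref{lem:principle} for $R=r$, and let $g(x):=(bN(r)+1)x^k$. It suffices to check conditions (a) and (b). For both, we use that the chromatic number of a union of graphs is at most the product of their chromatic numbers.

In a grouping of $\PP$, the groups of one color are vertex-disjoint. Together they define a graph of chromatic number at most $\max_\QQ\varphi(\QQ)$. Hence $\varphi(\PP)\leq(\max_\QQ\varphi(\QQ))^k$, which gives (a).

For (b), let $|Y|\leq b$, and let $\PP'$ consist of the paths of $\PP$ that are not in $\PP-Y$. Fix $y\in Y$. Each path that meets $B(y,\mu)$ has a terminal subpath starting in this ball, and the ball has weak diameter at most $\lambda$. By \cref{lem:order}, every $L$-scattered set of last vertices of these paths has size less than $N(r)$. Taking all $y\in Y$, we cover the last vertices of the paths of $\PP'$ with at most $bN(r)$ balls of radius $L$.

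Color each vertex of $G$ by the first of these balls that contains it, with one extra color for the vertices in none. A path of $\PP'$ has its last vertex in one of the balls, and its two ends are more than $2L$ apart. So its ends get different colors. Hence $\varphi(\PP')\leq bN(r)+1$, and $\varphi(\PP)\leq(bN(r)+1)\,\varphi(\PP-Y)$.
\end{proof}

It remains to pass to arbitrary $H$ and $K$.

\begin{proof}[Proof of \cref{thm:main,thm:centered}]
Let $h:=\max(2,|V(H)|)$. Let $c$ be the larger value of $4L$, and $f(r)$ the larger value of $N(r)+N'(r)$, over the two cases $\Delta=0$ and $\Delta=D$.

Let $G$ have no $K$-fat $H$ minor. By \cref{lem:basic}(ii), the results above apply to $G^K$. Take its order. Keeping every $K$-th vertex and the last vertex of a path of length at most $rK$ in $G$ gives a path of length at most $r$ in $G^K$ with the same ends. Hence the set $\WR_{rK}[v]$ of $G$ is contained in the set $\WR_r[v]$ of $G^K$. Balls of radius $L$ in $G^K$ are balls of radius $LK$ in $G$. So \cref{lem:wreach} gives the first part of \cref{thm:main}.

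If $G$ is $H$-induced-minor-free, then so are all its induced subgraphs. By \cref{lem:basic}(i), \cref{lem:wreach} applies to $G$ itself with $\Delta=0$ and $L=536$. This is the second part.

For \cref{thm:centered}, color $G^K$ by \cref{lem:color}. Let $Z$ be a connected subgraph of $G$ of diameter at most $rK$, and let $u$ be its smallest vertex. For every vertex $v$ of $Z$, we have $u\in\WR_r[v]$ in $G^K$. So the vertices of $Z$ with the color of $u$ are within distance $2LK$ of $u$ in $G$. They form a non-empty set of weak diameter at most $4LK\leq cK$.
\end{proof}

\section{Proof of \cref{cor:main}}

Take $c$, $f$, and an order of $V(G)$ from \cref{thm:main}. By \cref{thm:dim}, $G$ has a $(k',2cK,D')$-partition, where $k'$ and $D'$ depend only on $H$ and $K$. We prove the corollary with $C:=2D'$.

Let $\Pi_r(v)$ be the set of parts that meet $\WR_r[v]$. A ball of radius $cK$ meets at most $k'$ parts, so $|\Pi_r(v)|\leq k'f(r)$. All three items rely on the following observation.
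\begin{quote}
$(*)$ If $d(u,v)\leq r$, then the smallest vertex $y$ of a shortest $u$--$v$ path lies in $\WR_r[u]\cap\WR_r[v]$. The part $P$ containing $y$ lies in $\Pi_r(u)\cap\Pi_r(v)$, and satisfies $d(u,P)+d(v,P)\leq d(u,v)$.
\end{quote}

(i) Let $r:=\lceil2D'/\varepsilon\rceil$, and choose a representative vertex in each part. For every $v$ and every $P\in\Pi_r(v)$, put in $G'$ a shortest path from $v$ to the representative of $P$. This uses at most $k'f(r)(r+D')n$ edges. By $(*)$, we have $d_{G'}(u,v)\leq d_G(u,v)+2D'$ whenever $d_G(u,v)\leq r$. In general, cut a shortest path of length $t$ into $\lceil t/r\rceil$ pieces of length at most $r$. Its ends are at distance at most $t+2D'\lceil t/r\rceil\leq(1+\varepsilon)t+C$ in $G'$.

(ii) Let $Y(v)$ be the set of vertices of $\WR_r[v]$ that lie in $\WR_r[a]$ for some $a\in A$. The vertices with $Y(v)=\emptyset$ form one class. By $(*)$, they are at distance more than $r$ from $A$, so there is nothing to check for them.

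For any other $v$, let $y$ be the largest vertex of $Y(v)$, and choose $a(v)\in A$ with $y\in\WR_r[a(v)]$. For $y'\in Y(v)$, concatenate witnessing paths from $a(v)$ to $y$, from $y$ to $v$, and from $v$ to $y'$. This walk has no vertex smaller than $y'$, so $y'\in\WR_{3r}[a(v)]$. Hence every part that meets $Y(v)$ lies in $\Pi_{3r}(a(v))$.

Classify $v$ by the vertex $a(v)$, the set of parts meeting $Y(v)$, and the distances from $v$ to these parts. In total there are at most $1+|A|(r+2)^{k'f(3r)}$ classes. Let $u,v$ be in the same class, and let $a\in A$ with $d(u,a)\leq r$. By $(*)$, some part $P$ meeting $Y(u)$ satisfies $d(u,P)+d(a,P)\leq d(u,a)$. Since $d(v,P)=d(u,P)$, we get $d(v,a)\leq d(u,a)+D'$.

(iii) The label of $v$ lists an identifier of $P$ and the distance $d(v,P)$, for each $P\in\Pi_r(v)$. From two labels, return the minimum of $d(u,P)+d(v,P)+D'$ over the parts $P$ listed in both, or $\infty$ if there is none. This value is at least $d(u,v)$. By $(*)$, it is at most $d(u,v)+D'$ whenever $d(u,v)\leq r$. \qed

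\end{document}
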